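\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Generic singularities of supercooled freezing]{The supercooled Stefan problem: generic singularities and their normal form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the singularities of the supercooled Stefan problem for generic initial data, in every dimension and with no upper bound on the supercooling. For a residual set of data, the free boundary of the maximal solution is smooth over the interior of the transition zone, except at a discrete set of space-time points. Each of these points is stable and has one of $d+1$ Morse types, ranging from the nucleation of a crystal to the disappearance of a drop. Near it, the freezing time has a normal form whose concave directions obey a law of the iterated logarithm with a universal constant. For analytic weights the transition zone is generically open, so the description covers every point that freezes at a positive time. Finally, each type occurs for an open set of data. This confirms a conjecture of Herrero and Vel\'azquez, and shows that for $d\geq2$ maximal solutions can nucleate stably below the critical supercooling.
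\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the supercooled Stefan problem
\begin{equation}\label{eq:stefan}
\begin{cases}
\eta_t-\Delta\eta=(\chi_{\{\eta>0\}})_t&\text{in }(0,\infty)\times\R^d,\\
\eta\geq0,\quad \eta(0,\cdot)=\mu\chi_U&\text{on }\R^d,
\end{cases}
\end{equation}
where $U$ is a bounded Lipschitz domain. The water occupies $\{\eta>0\}$ and has temperature $-\eta$. The evolution is encoded by the \emph{freezing time} $s(x)=\inf\{t>0:\eta(t,x)=0\}$. We write
\[
E=\{s>0\},\qquad \Sigma=\{0<s<\infty\},
\]
and call $\Sigma$ the \emph{transition zone}. Its interior is denoted by $\Sigma^\circ$.

Weak solutions of \eqref{eq:stefan} are far from unique. Choi, Kim and Kim \cite{CKK} constructed a distinguished one, the \emph{maximal solution}, for each \emph{weight} $u$, that is, each smooth positive function on $\overline U$ with $\Delta u<0$ (see Section \ref{ss:maximal}). Chu, Kim and Munoz \cite{CKM} showed that a general weak solution can freeze along a prescribed fractal. For maximal solutions they proved that $\Sigma\setminus\Sigma^\circ$ has dimension at most $d-1$, and at most $d-2$ if $u$ is analytic. Over $\Sigma^\circ$, the potential $w(t,x)=\int_t^\infty\eta(t',x)\,dt'$ solves
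\begin{equation}\label{eq:obs}
w_t-\Delta w=-\chi_{\{w>0\}},\qquad w\geq0,\qquad w_t<0\ \text{ in }\{w>0\}.
\end{equation}
For \eqref{eq:obs}, Engelstein, Kim and Munoz \cite{EKM} proved that $s$ is $C^1$ and that the singular points of the free boundary are the critical points of $s$. They also showed that the singular set has parabolic dimension at most $d$, and at most $d-1$ once a zero-dimensional set of times is removed.

One cannot go below $d-1$ for all solutions, because a one-dimensional singularity produces a hyperplane of singular points. Nor can singularities be perturbed away, since a strict extremum of $s$ persists. It is therefore natural to ask what the singularities of a \emph{typical} solution look like. In one dimension, Herrero and Vel\'azquez \cite{HV96} found a blow-up profile with a log-log correction and conjectured that it occurs for an open set of data; see \cite[Sec.~1.1]{EKM}, where the question is left open. In the plane, cusp formation was studied by formal asymptotics in \cite{HMV}. We answer the question in all dimensions.

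To state the results we need some terminology. For $z_0=(t_0,x_0)$ let $Q_r^-(z_0)=(t_0-r^2,t_0]\times B_r(x_0)$. At a singular point $z_0$, the rescalings $r^{-2}w(t_0+r^2t,x_0+rx)$ converge on $\{t\leq0\}$ to a polynomial
\begin{equation}\label{eq:p}
p(t,x)=-mt+\tfrac12x\cdot Ax,\qquad m\geq0,\quad A\geq0,\quad m+\tr A=1.
\end{equation}

\begin{definition}\label{def:nondeg}
A singular point $z_0$ is \emph{degenerate} if there is $e\in\R^d\setminus\{0\}$ such that
\[
\sup_{Q_r^-(z_0)}|\p_ew|=O(r^{3/2})\qquad\text{as }r\to0.
\]
Otherwise it is \emph{nondegenerate}, and its \emph{index} is $n=\dim\ker A$.
\end{definition}

For a smooth function this condition would say that the spatial Hessian is invertible. Here $A$ may have a kernel, along which the Hessian tends to zero more slowly than any power.

\begin{definition}\label{def:X}
For bounded densities $\mu,\nu$ on $U$, write $\mu\preceq\nu$ if the Newtonian potential $\Delta^{-1}(\nu-\mu)$ is nonnegative and vanishes outside $U$. Let $\cX$ be the set of $\mu\in C^\infty(\overline U)$ such that $\min\mu>0$, $\nabla\mu\neq0$ on $\{\mu=1\}$, and $\mu\preceq\nu_0$ for some $\nu_0\geq0$ with $\sup\nu_0<1$.
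\end{definition}

The last requirement is the slack condition under which maximal solutions are constructed in \cite{CKK,CKM}. By Sard's theorem, $\cX$ is dense among the positive smooth data satisfying it. The set $\cX$ is open in $C^\infty(\overline U)$, hence a Baire space. It contains all smooth $0<\mu<1$, as well as data with arbitrarily large maximum.

\begin{theorem}[Generic regularity]\label{thm:generic}
Let $d\geq1$ and fix a weight $u$. There is a residual set of $\mu\in\cX$ for which the maximal solution has the following properties.
\begin{enumerate}
\item[(i)] Every singular point over $\Sigma^\circ$ is nondegenerate. In particular, these points are isolated in space-time.
\item[(ii)] If $u$ is real analytic in $U$, then $\Sigma$ is open and $\p\Sigma\cap E$ is an analytic hypersurface. Consequently, in each compact subset of $(0,\infty)\times E$, the free boundary is a smooth hypersurface moving with finite speed, apart from finitely many nondegenerate singular points.
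\end{enumerate}
\end{theorem}

Only the initial temperature is perturbed; the domain and the weight stay fixed. The theorem makes no claim at $\p U$ or on the null set $U\setminus E$ of initial freezing, where singular points might accumulate.

The next result describes a nondegenerate point. Decompose $x=x_++x_-$ with $x_-\in\ker A$ and $x_+\perp\ker A$. When $m>0$, the polynomial \eqref{eq:p} continues to $t>0$ as a unique self-similar solution $W_A$ of \eqref{eq:obs}, which describes a growing crystal. Its freezing time $S_A$ depends only on $x_+$, is homogeneous of degree two, and is positive for $x_+\neq0$.

\begin{theorem}[Normal form]\label{thm:normal}
Let $(t_0,x_0)$ be a nondegenerate singular point of a solution of \eqref{eq:obs}. Then it is an isolated singular point, $m>0$, and, as $x\to0$,
\begin{equation}\label{eq:normal}
s(x_0+x)=t_0+S_A(x_+)-\frac{|x_-|^2}{4\log\log(1/|x|)}+o\Big(|x_+|^2+\frac{|x_-|^2}{\log\log(1/|x|)}\Big).
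\end{equation}
If the index $n$ is positive, then, locally uniformly in $\{t<0\}$ as $r\to0$,
\begin{equation}\label{eq:normal w}
\frac{w(t_0+r^2t,x_0+rx)}{r^2}=p(t,x)-\frac{m}{4\log\log(1/r)}\big(|x_-|^2+2nt+o(1)\big).
\end{equation}
\end{theorem}

Thus $s$ behaves like a Morse function of index $n$. Index $0$ is the nucleation of a crystal, and the intermediate indices are saddles. At index $d$ a drop disappears. At time $t_0-\tau$ that drop is asymptotically a ball of radius $2\sqrt{\tau\log\log(1/\tau)}$, which is the rate found in \cite{HV96} for $d=1$. It is also the threshold in the law of the iterated logarithm for the Brownian motion generated by $\Delta$. The constant in \eqref{eq:normal} depends neither on the dimension nor on $p$.

\begin{theorem}[Stability]\label{thm:stable}
Let $z_0$ be a nondegenerate singular point of a solution $w$ of \eqref{eq:obs}, and let $w^i$ be solutions converging to $w$ uniformly near $z_0$. There is a neighborhood of $z_0$ in which $w^i$ has exactly one singular point for all large $i$. This point is nondegenerate, has the same index as $z_0$, and converges to $z_0$.
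\end{theorem}

Finally, none of the $d+1$ types can be omitted.

\begin{theorem}[All types occur]\label{thm:examples}
Let $U=B_1$, $u=2-|x|^2$ and $n\in\{0,\dots,d\}$. There is a nonempty open set of $\mu\in\cX$ whose maximal solutions have a nondegenerate singular point of index $n$ over $\Sigma^\circ$. If $d\geq2$ and $n\leq d-1$, this set can be chosen inside $\{\mu<1\}$.
\end{theorem}

The case $n=d$, together with \eqref{eq:normal w}, proves the conjecture of Herrero and Vel\'azquez in the form recorded in \cite{EKM}, in every dimension. The case $n=0$ settles a question of \cite{CKM}. It is shown there that one-dimensional and radial maximal solutions do not nucleate when $\mu\leq1$, and it is asked whether this threshold governs nucleation in general. It does not.

\subsection{Main ideas}

Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:linear} we show that, near a singular point, the difference of two solutions evolves from one dyadic scale to the next almost as a caloric function does. The reason is that the ice is nearly invisible to Brownian motion there. This gives invariant cones, in the spirit of Merle and Zaag \cite{MZ}.

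In Section \ref{sec:stationary} we exclude blow-ups with $m=0$. The ice near such a point would be a thin needle. We compute its cross-sections and find that a bounded ratio of Gaussian averages would have to diverge.

Section \ref{sec:nondeg} contains the proofs of Theorems \ref{thm:normal} and \ref{thm:stable}. The ice enters the evolution of the averaged Hessian only through the Gaussian tail, and only in its most concave directions. This mechanism equalizes the small eigenvalues and produces the iterated logarithm.

Theorem \ref{thm:generic} is proved in Section \ref{sec:generic} by a Sard-type argument. We use perturbations of $\mu$ that leave $\Sigma$ unchanged. Since the ice only grows, the adjoint linearized equation is log-convex, whatever singularities occurred earlier. We can therefore prescribe the unstable modes at a given singular point. The perturbation parameter turns out to be a Lipschitz function of the singular point, and degenerate points are critical points of this function. Part (ii) comes from a penalization of the dual problem. The examples are built in Section \ref{sec:examples}.

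Steering unstable modes by backward uniqueness goes back to Herrero and Vel\'azquez \cite{HV92}, for semilinear blow-up. For mean curvature flow, nondegenerate singularities and their stability were studied by Sun and Xue \cite{SX1,SX2}, and their genericity was established by Sz\'ekelyhidi \cite{Sz} and by Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}. Our results are analogues of theirs. For generic regularity in the obstacle problem and for the melting Stefan problem, see Figalli, Ros-Oton and Serra \cite{FRS20,FRS24}; exact radial melting rates are obtained in \cite{KW}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The parabolic obstacle problem}

In Sections \ref{sec:prelim}--\ref{sec:nondeg}, a \emph{solution} is a solution of \eqref{eq:obs} in an open set. We write $\chi=\chi_{\{w=0\}}$, and we let $\eta=-w_t$ in $\{w>0\}$ and $\eta=0$ elsewhere. Then $-\eta$ is the right time derivative of $w$ at every point, and $\p_hw$ is defined by linearity for $h\in\R^{1+d}$. We set $Q_r=(-r^2,r^2)\times B_r$ and $w_{z,r}(t,x)=r^{-2}w(z+(r^2t,rx))$. The class of polynomials \eqref{eq:p} is denoted by $\cP$.

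\begin{theorem}[\cite{CPS,Bla}, {\cite[Thm.~1.2 and Sec.~4]{EKM}}]\label{thm:known}
Let $w$ be a solution and let $z_0=(t_0,x_0)$ be a free boundary point.
\begin{enumerate}
\item[(i)] $D^2w$ and $w_t$ are locally bounded in terms of $\sup w$.
\item[(ii)] Near $z_0$ one has $\{w>0\}=\{t<s(x)\}$ with $s\in C^1$.
\item[(iii)] If $\nabla s(x_0)\neq0$, then $z_0$ is regular: $s$ is smooth near $x_0$, and $w_{z_0,r}\to\frac12(x\cdot e)_+^2$ along a subsequence, for some unit vector $e$. If $\nabla s(x_0)=0$, then $z_0$ is singular: $w_{z_0,r}\to p\in\cP$ locally uniformly on $\{t\leq0\}$.
\item[(iv)] If $z_0$ is singular and $m=0$, then $\dim\ker A\leq d-2$.
\end{enumerate}
\end{theorem}

By (iv), the set $\{p=0,\ t<0\}$ is always polar for the heat equation.

The difference $f$ of two solutions is caloric where both are positive, and $f^+$, $f^-$ are subcaloric. The same is true of $w-p$, for $p\in\cP$, in any time interval in which $p\geq0$. Consider also the generators of the symmetries,
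\[
X=\lambda\p_t+e\cdot\nabla+\sigma(2t\p_t+x\cdot\nabla),\qquad \widehat Xw=Xw-2\sigma w .
\]
If $\Phi_h$ is the flow of $X$, then $w^h=e^{-2\sigma h}w\circ\Phi_h$ is a solution and $\widehat Xw=\p_hw^h|_{h=0}$. Hence $(\widehat Xw)^\pm$ are subcaloric.

The next lemma is a form of Caffarelli's directional monotonicity argument \cite{Caf}. Put $c_d=1/(2d+1)$.

\begin{lemma}[Ordering]\label{lem:order}
Let $w$ be a solution near the closure of $Q=Q_R^-(z_1)$, and let $\theta>0$.
\begin{enumerate}
\item[(i)] If $W\geq0$ is continuous, $W_t-\Delta W\geq-1$, and $W-w\geq\theta(w-c_dR^2)$ in $Q$, then $W(z_1)\geq(1+\theta)w(z_1)$.
\item[(ii)] If $z_1$ is a free boundary point and $\widehat Xw\geq\theta(w-c_dR^2/2)$ a.e.\ near $\overline Q$, then $X(s(x)-t)\geq0$ at $z_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $W-(1+\theta)w+\theta c_d(|x-x_1|^2+t_1-t)$ is supercaloric in $Q\cap\{w>0\}$. It is nonnegative on $\{w=0\}$ and on the parabolic boundary of $Q$. This proves (i).

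In (ii), for small $h>0$ we have $w^h-w\geq h\theta(w-c_dR^2)$ near $\overline Q$. By (i), $w^h\geq w$ near $z_1$. Thus $\Phi_h$ maps $\{t<s\}$ into itself near $z_1$, and the claim follows by differentiating in $h$.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $z_0$ be a free boundary point of a solution $w$.
\begin{enumerate}
\item[(i)] If solutions $w^i$ converge to $w$ uniformly near $z_0$, then $s^i\to s$ uniformly near $x_0$. If $z_0$ is regular, then $|\nabla s^i|\geq c>0$ near $x_0$ for large $i$. In particular, limits of singular points are singular.
\item[(ii)] Near $z_0$, one has $\eta\geq cw$ and $D^2w\geq-C\eta I$ in $\{w>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma \ref{lem:order}(i) with $W=0$ shows that a solution which is smaller than $c_dR^2$ on $\overline{Q_R^-(z_1)}$ vanishes at $z_1$. Hence, for large $i$, $w^i$ vanishes on any given compact subset of $\{t>s\}$ and is positive on any given compact subset of $\{t<s\}$. If $z_0$ is regular, then after a rescaling $w^i$ and $\nabla w^i$ are as close as we wish to $\frac12(x\cdot e)_+^2$ and its gradient in $Q_2$. Lemma \ref{lem:order}(ii) applies with $R=\theta=1$ and $X=\kappa\p_t+\p_e$, for a small $\kappa>0$. It gives $\p_es^i\geq\kappa$.

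(ii) Fix a small $R$. On a compact neighborhood of $z_0$ we have $\eta\geq c_1>0$ wherever $w\geq c_dR^2/4$. Lemma \ref{lem:order}(i), with $W=w(t-h,x)$ and $\theta=ch$, gives $\eta\geq cw$.

Next take $W=\frac12(w(t,x+he)+w(t,x-he))$ with $|e|=1$, so that $W\geq w-C_0h^2$. Let $\tilde w=w(t+\Gamma h^2,x)$ and $\theta=2C_0h^2/(c_dR^2)$. The inequality $W-\tilde w\geq\theta(\tilde w-c_dR^2)$ is clear where $\tilde w\leq c_dR^2/2$. Elsewhere $w-\tilde w\geq c_1\Gamma h^2$, so it holds if $\Gamma$ is large. Thus $W\geq\tilde w$, and letting $h\to0$ gives $w_{ee}\geq-2\Gamma\eta$.
\end{proof}

\subsection{Gaussian averages}

Whenever a singular point is fixed, we move it to the origin and dilate so that $w$ is defined near $\overline{Q_2}$, with $\{w>0\}=\{t<s(x)\}$ there. We write $p$ for its blow-up, $K=\ker A$, and $w_r=w_{0,r}$. The notation $f=O(r^a)$ means $\sup_{Q_r^-}|f|\leq Cr^a$.

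Let $G(t,x)=(-4\pi t)^{-d/2}e^{|x|^2/4t}$ and $\gamma=G(-1,y)\,dy$. Let $H=L^2(\gamma)$, with norm $\|\cdot\|$. Then $H=\bigoplus_\ell H_\ell$, where $H_\ell$ consists of the values at $t=-1$ of the caloric polynomials that are parabolically homogeneous of degree $\ell$. Fix $\zeta\in C_c^\infty(B_1)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_{1/2}$, and set
\[
[f]_r(y)=(\zeta f)(-r^2,ry).
\]
With $\tau=r^2$, terms of size $O(e^{-c/\tau})$ will be called \emph{negligible}.

Suppose that $|f|\leq N$ and $|f|$ is subcaloric in $[-r^2,0]\times B_1$. By the maximum principle,
\begin{equation}\label{eq:sub}
|f(t,x)|\leq e^{(t+r^2)\Delta}\big(\zeta|f|(-r^2,\cdot)\big)(x)+CNe^{-c/r^2}\quad\text{in }[-r^2,0]\times B_{1/4}.
\end{equation}
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:sup}
\sup_{Q^-_{r/2}}|f|\leq C\|[f]_r\|+CNe^{-c/r^2}.
\end{equation}
If the hypotheses also hold for positive times, then $Q_{r/2}^-$ may be replaced by $Q_{r/2}$.

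We define the averaged Hessian and its defect by
\[
M(\tau)=\int\zeta w\,D^2G\,dx,\qquad L(\tau)=A-M(\tau),\qquad \e(\tau)=|L(\tau)|.
\]
Such integrals are taken at time $-\tau$, and $|\cdot|$ is the operator norm. We have $L(0+)=0$. Since $w_t-\Delta w=\chi-1$, for a.e.\ $\tau$ and up to negligible terms,
\begin{equation}\label{eq:L}
L'(\tau)=\int\zeta\chi\,D^2G\,dx,\qquad \tr L(\tau)=\int\zeta(\eta+\chi)G\,dx-m .
\end{equation}

\begin{lemma}[Monneau's formula \cite{Bla,LM,FRS24}]\label{lem:monneau}
If the origin is singular and $\tilde p\in\cP$, then $r^{-4}\|[w-\tilde p]_r\|^2+Ce^{-c/r^2}$ is nondecreasing for small $r$. The constants depend only on $d$ and $\sup w$.
\end{lemma}

\begin{proof}
We recall the computation, which does not use the sign of $w_t$. Let $F=r^{-2}[w-\tilde p]_r$ and $\mathcal W=\|\nabla F\|^2-\|F\|^2$. Let a dot denote $d/d\log\tau$. Up to negligible terms,
\[
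\dot{\mathcal W}=2\|\dot F\|^2,\qquad (\|F\|^2)^{\textstyle\cdot}=2\mathcal W+2\int\tilde p(-1,\cdot)\,[\chi]_r\,d\gamma .
\]
Moreover $\mathcal W(0+)=0$, because $p-\tilde p$ is caloric and homogeneous of degree two. The claim follows.
\end{proof}

We say that a solution $\tilde w$ is \emph{$R$-flat at $(z,r)$} if $|\tilde w_{z,r}-p|<1/R$ on $\overline{Q_R^-}$. Here $p$ is the fixed blow-up of $w$ at the origin. Neighborhoods of the pair $(w,0)$ refer to uniform convergence on $Q_2$.

\begin{lemma}[Uniform flatness]\label{lem:flat}
For each $R$ there are $r_R>0$ and a neighborhood of $(w,0)$ with the following property. If $(\tilde w,\tilde z)$ lies in it and $\tilde z$ is singular for $\tilde w$, then $\tilde w$ is $R$-flat at $(\tilde z,r)$ for all $r\leq r_R$.
\end{lemma}

\begin{proof}
Choose $r_1$ so that $r_1^{-2}\|[w-p]_{r_1}\|$ and $e^{-c/r_1^2}$ are very small. This persists for $\tilde w(\tilde z+\cdot)$, and passes to all smaller radii by Lemma \ref{lem:monneau}. Now apply \eqref{eq:sup} at radius $4Rr$.
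\end{proof}

\subsection{Maximal solutions}\label{ss:maximal}

Fix a weight $u$. The conditions defining $\cX$ are open in the $C^1$ norm. Indeed, if $\mu\preceq\nu_0$, then $\mu+g\preceq(1-\theta)\nu_0+\theta\mu+g$. The right-hand side lies between $0$ and a constant less than $1$ when $\theta$ is small and $|g|\leq\theta\min\mu$.

For $\mu\in\cX$ consider the primal problem and the dual functional
\[
\min\Big\{\int u\nu:\ 0\leq\nu\leq\chi_U,\ \mu\preceq\nu\Big\},\qquad J_\mu(\psi)=\int_U\big((\psi-u)^+-\psi\mu\big).
\]
The functional $J_\mu$ is minimized over nonnegative subharmonic $\psi\in L^1(U)$. We use the following results of \cite{KK,CKK,CKM}. The numbers refer to \cite{CKM}, whose time variable is twice ours.

\begin{proposition}\label{prop:max}
Let $\mu\in\cX$.
\begin{enumerate}
\item[(a)] \textup{(Prop.~2.5, Lem.~2.7, Def.~2.8)} The primal problem has a unique minimizer $\nu$. Let $v=\Delta^{-1}(\nu-\mu)$, and let $w\geq0$ solve $w_t-\Delta w=-\nu\chi_{\{w>0\}}$ with $w(0,\cdot)=v$. The maximal solution is $\eta=-w_t$. It is the density of Brownian motion started from $\mu$ and killed on $\{w=0\}$, and $\{\eta>0\}=\{w>0\}$ for $t>0$. One has $\nu=\chi_\Sigma$ a.e., $E=\{v>0\}$ and $|U\setminus E|=0$.
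\item[(b)] \textup{(Lem.~5.1, Prop.~5.3)} $J_\mu$ attains its minimum, which is $-\int u\nu$. Every minimizer $\psi$ is harmonic in $E$, and $f=(\psi-u)|_E$ satisfies
\[
\{f>0\}\subset\Sigma\subset\{f>0\}\cup\{f=|\nabla f|=0\}.
\]
\item[(c)] \textup{(Lem.~5.2, Lem.~7.2)} An open set $O\subset E$ with $|O\setminus\Sigma|=0$ is contained in $\Sigma$. Also, $\mu<1$ on $\p U$.
\item[(d)] \textup{(Thm.~1.7, Lem.~7.1, Rem.~7.4, Lem.~7.7)} If $\mu_i\to\mu$ in $\cX$, then $\nu_i\to\nu$ in $L^1$ and $w_i\to w$ locally uniformly on $[0,\infty)\times\R^d$. Minimizers of $J_{\mu_i}$ converge in $L^1_{\rm loc}(U)$, along a subsequence, to a minimizer of $J_\mu$.
\item[(e)] \textup{(Lem.~3.2)} Let $O$ be bounded and open, and let $\tilde v\geq0$ vanish outside $O$ and have bounded Laplacian. Then $\int_O\psi\,\Delta\tilde v\geq0$ for every subharmonic $\psi\in L^1(O)$.
\end{enumerate}
\end{proposition}

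In (b) the set $\{f=0\}$ is null, because $f$ is smooth and $\Delta f>0$.

\section{Linearization at a singular point}\label{sec:linear}

In this section we fix a singular point at the origin and compare differences of solutions with caloric functions. For the latter, passing from scale $r$ to scale $r/2$ amounts to applying
\[
(Tg)(y)=(e^{\frac34\Delta}g)(y/2).
\]
This operator acts as $2^{-\ell}$ on $H_\ell$. It is therefore Hilbert--Schmidt on $H$, with a positive kernel $\mathsf k\in L^2(\gamma\otimes\gamma)$.

\begin{lemma}[One step]\label{lem:step}
For every $\delta>0$ there is $R$ such that the following holds for $r\leq R^{-2}$. Let $w^1,w^2$ be solutions that are $R$-flat at $(0,r)$, and let $f$ be $w^1-w^2$, $w^1-p$ or $\p_hw^1$. If $|f|\leq N$ on $[-r^2,0]\times B_1$, then
\begin{equation}\label{eq:step}
\|[f]_{r/2}-T[f]_r\|\leq\delta\big(\|[f]_r\|+Nr^4\big).
\end{equation}
\end{lemma}

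\begin{proof}
The third case follows from the first by taking difference quotients. In the first two cases, $f(r^2t,rx)$ is caloric in $\{-1<t<0\}$ outside the closed set
\[
\mathcal N_R=\{p\leq1/R\}\cup\{|x|\geq R/2\}.
\]
Let $F$ and $\overline F$ be the caloric extensions of $[f]_r$ and $|[f]_r|$ from time $-1$. For $|ry|\leq1/4$, run a Brownian motion backward in time from $(-1/4,y/2)$, until it meets $\mathcal N_R$ or reaches time $-1$. If it does not meet $\mathcal N_R$, then $f(r^2t,rx)-F$ vanishes at the stopping point. If it does, then by \eqref{eq:sub} this difference is at most $2\overline F+CNe^{-c/r^2}$ in absolute value. By the strong Markov property,
\[
|[f]_{r/2}-T[f]_r|(y)\leq2\int\mathsf k(y,y')\,b_R(y,y')\,|[f]_r(y')|\,d\gamma(y')+CNe^{-c/r^2}.
\]
Here $b_R(y,y')$ is the probability that the Brownian bridge from $(-1/4,y/2)$ to $(-1,y')$ meets $\mathcal N_R$. The region $|ry|>1/4$ contributes at most $CNe^{-c/r^2}$ to the norm.

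As $R\to\infty$, $b_R$ decreases to the probability of meeting $\{p=0\}$. That probability is zero for a.e.\ $(y,y')$, by polarity. Hence $\mathsf k\,b_R\to0$ in $L^2(\gamma\otimes\gamma)$, and \eqref{eq:step} follows.
\end{proof}

Fix $r_0>0$ and let $r_j=2^{-j}r_0$. For $\ell\in\{0,1,2\}$ and a bound $N>0$ as above, set
\[
\alpha_j^\ell(f)=\|\Pi_{\leq\ell}[f]_{r_j}\|,\qquad \beta_j^\ell(f)=\|\Pi_{>\ell}[f]_{r_j}\|+Nr_j^4,
\]
where $\Pi$ denotes the orthogonal projections associated with $\bigoplus H_\ell$.

\begin{lemma}[Invariant cones]\label{lem:cone}
Let $\kappa\in(0,1]$, and suppose that \eqref{eq:step} holds at $r=r_j$ with $\delta\leq\kappa/1000$.
\begin{enumerate}
\item[(a)] If $\alpha_j^\ell\geq\kappa\beta_j^\ell$, then
\[
\alpha_{j+1}^\ell\geq2^{-\ell-1/4}\alpha_j^\ell,\qquad \frac{\beta_{j+1}^\ell}{\alpha_{j+1}^\ell}\leq\frac35\,\frac{\beta_j^\ell}{\alpha_j^\ell}+5\delta .
\]
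In particular, the conditions $\alpha^\ell\geq\kappa\beta^\ell$ and $\alpha^\ell\geq4\beta^\ell$ are each preserved.
\item[(b)] If $\alpha_j^\ell<\kappa\beta_j^\ell$, then $\beta_{j+1}^\ell\leq2^{-\ell-3/4}\beta_j^\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Omitting the superscript, \eqref{eq:step} gives
\[
\alpha_{j+1}\geq2^{-\ell}\alpha_j-\delta(\alpha_j+\beta_j),\qquad \beta_{j+1}\leq2^{-\ell-1}\beta_j+\delta(\alpha_j+\beta_j).
\]
In case (a) we obtain $\alpha_{j+1}\geq0.99\cdot2^{-\ell}\alpha_j$ and $\beta_{j+1}\leq2^{-\ell}(0.51\beta_j+4\delta\alpha_j)$. In case (b) we obtain $\beta_{j+1}\leq0.51\cdot2^{-\ell}\beta_j$.
\end{proof}

\begin{lemma}[Dominant mode]\label{lem:mode}
Let $f$ be $w-p$ or $\p_hw$, and suppose that $f$ is not $O(r^{5/2})$. Let $\ell\in\{0,1,2\}$ be the least integer such that $f$ is not $O(r^{\ell+1/2})$. Then $\beta_j^\ell=o(\alpha_j^\ell)$ and $\|[f]_r\|=r^{\ell+o(1)}$.

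Moreover, as $r\to0$, the functions $f(r^2t,rx)/\|[f]_r\|$ are locally bounded on $\{t\leq0\}$. Along subsequences they converge to a nonzero caloric polynomial, homogeneous of degree $\ell$. The convergence is smooth on compact subsets of $\{t<0,\ p>0\}$, and holds in Gaussian $L^2$ at each negative time.
\end{lemma}

\begin{proof}
Estimate \eqref{eq:step} holds at $r_j$ with $\delta=\delta_j\to0$. If $\alpha_j^\ell<\beta_j^\ell$ for all large $j$, then Lemma \ref{lem:cone}(b) and \eqref{eq:sup} give $f=O(r^{\ell+3/4})$, which is false. Hence part (a) applies from some index on, and $\beta_j^\ell/\alpha_j^\ell\to0$.

Let $\ell\geq1$ and $\kappa>0$. If $\alpha_j^{\ell-1}\geq\kappa\beta_j^{\ell-1}$ for one large $j$, then $\alpha_i^{\ell-1}\geq cr_i^{\ell-3/4}$ for all $i\geq j$. This contradicts $f=O(r^{\ell-1/2})$. So the $H_\ell$ component dominates, and $\|[f]_{r_{j+1}}\|/\|[f]_{r_j}\|\to2^{-\ell}$.

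By \eqref{eq:sup}, the normalized functions at $r=r_j$ are bounded by $CR^3$ on $Q_R^-$ for $1\leq R\leq c/r_j$. Any subsequential limit is caloric in $\{t<0\}$ off a polar set, hence everywhere. It has polynomial growth, so it is a polynomial. By dominated convergence, its value at $t=-1$ is a unit vector of $H_\ell$. General radii are handled by comparison with the nearest $r_j$.
\end{proof}

\begin{lemma}[Second blow-up]\label{lem:second}
Suppose that $w-p$ is not $O(r^{5/2})$. Then $\e(\tau)=\tau^{o(1)}$, and $L(\lambda\tau)=L(\tau)+o(\e(\tau))$ locally uniformly in $\lambda>0$. Along subsequences, and in the sense of Lemma \ref{lem:mode},
\[
\frac{L(r^2)}{\e(r^2)}\to\Lambda,\qquad \frac{w_r-p}{\e(r^2)}\to q=-\tfrac12x\cdot\Lambda x-t\tr\Lambda .
\]
Every such limit has the form $\Lambda=D-cI$, where $D\geq0$ has range in $K$, $c\geq0$, and $cm=0$.
\end{lemma}

\begin{proof}
Since $w-p=O(r^2)$, Lemma \ref{lem:mode} applies with $\ell=2$. Testing against $D^2G$ at time $-\lambda$ identifies the Hessian of the limit, and proves all but the last statement.

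Let $\tilde p\in\cP$ have Hessian $\tilde A$. By Lemma \ref{lem:monneau}, $\|w_r-\tilde p\|^2\geq\|p-\tilde p\|^2$ at $t=-1$, up to negligible terms. Expanding and dividing by $\e(r^2)$ gives $\langle q,p-\tilde p\rangle_H\geq0$, that is, $\Lambda:(\tilde A-A)\geq0$. Thus $A$ minimizes $\Lambda:\tilde A$ over $\{\tilde A\geq0,\ \tr\tilde A\leq1\}$. The stated form of $\Lambda$ is the Lagrange multiplier condition.
\end{proof}

\section{Absence of stationary blow-ups}\label{sec:stationary}

Theorem \ref{thm:known}(iv) excludes $m=0$ when $d\leq2$. We now exclude it in every dimension.

\begin{proposition}\label{prop:m}
At every singular point, $m>0$.
\end{proposition}

\begin{proof}
Suppose that $m=0$. Let $n=\dim K$ and $k=d-n\geq2$. Now $p\geq0$ for all times, so $|w-p|$ is subcaloric for $t>0$ as well. By \eqref{eq:sup}, $w_r\to p$ on all of $\R^{1+d}$. For the same reason, the local bounds and the convergence in Lemma \ref{lem:second} extend to all times.

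\smallskip\noindent\emph{Step 1: a bounded ratio.}
By Lemma \ref{lem:basic}(ii), $\eta$ is not $O(r^{5/2})$. Its dominant mode is nonnegative, so it has degree $0$. Hence $\eta$ has size $r^{o(1)}$ at scale $r$, away from $K$. Since $(w-p)_t=-\eta$, it follows that $w-p$ is not $O(r^{5/2})$.

Let $\Lambda=D-cI$ be a limit in Lemma \ref{lem:second}. The inequalities $\eta\geq0$ and $D^2w\geq-C\eta I$ give $\tr\Lambda\geq0$ and $\Lambda|_K\leq C\tr\Lambda$. If $\tr\Lambda=0$, then $\Lambda\leq0$ on both $K$ and $K^\perp$, and so $\Lambda=0$. This is impossible because $|\Lambda|=1$. Therefore $\tr L\geq c_0\e$ for small $\tau$, and the quadratic form on $K$
\[
\rho(\tau)=\frac{L(\tau)|_K}{\tr L(\tau)}
\]
is bounded. Each of its limits satisfies
\begin{equation}\label{eq:trrho}
\tr\rho=\frac{\tr D-cn}{\tr D-cd}\geq1 .
\end{equation}

\smallskip\noindent\emph{Step 2: the gradient of $s$.}
Let $s_r(x)=r^{-2}s(rx)$. We claim that
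\begin{equation}\label{eq:grad}
\nabla_Ks_r+\rho(r^2)x_-\to0,\qquad x\cdot\nabla s_r-2s_r\to0,
\end{equation}
uniformly on bounded subsets of the free boundary of $w_r$.

Pass to a subsequence along which Lemma \ref{lem:second} holds and $\rho(r^2)\to\rho$. Let free boundary points $z_r$ converge to $z_*=(t_*,x_*)$; necessarily $x_*\in K$. Let $Y$ be either $\p_e$ with $e\in K$, or $\pm(2t\p_t+x\cdot\nabla)$. Put $X=Y-\lambda\p_t$. Then $\widehat Xp=0$. Off $\R\times K$, the functions $g_r=\widehat Xw_r/\tr L(r^2)$ converge to $\lambda-e\cdot\rho x_-$ in the first case, and to $\lambda$ in the second.

These functions are bounded in $L^2_{\rm loc}$. For spatial derivatives this is Caccioppoli's inequality for $w_r-p$. The temperature is nonnegative and subcaloric, and its time integral is controlled by $w_r-p$, which bounds the time derivative.

Suppose that the limit of $g_r$ is positive at $z_*$, hence at least $2\kappa>0$ on some $z_*+Q_{3R}$. Then $g_r^-\to0$ in $L^1$ there. Being subcaloric, $g_r^-$ tends to zero uniformly on $z_*+Q_{2R}$. On the part of this cylinder where $w_r\geq c_dR^2/4$ we have $g_r\geq\kappa$ for small $r$. Hence $g_r\geq\theta(w_r-c_dR^2/2)$ for a fixed small $\theta$. Lemma \ref{lem:order}(ii) gives $Y(s_r-t)\geq-\lambda$ at $z_r$. Optimizing in $\lambda$ and replacing $Y$ by $-Y$ proves \eqref{eq:grad}.

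\smallskip\noindent\emph{Step 3: cross-sections of the ice.}
We work in a small fixed neighborhood of the origin, whose complement contributes only negligible terms. Since $w_r\to p$, we have $|x_+|^2=o(|x_-|^2+|s(x)|)$. The function $g=s|_{K^\perp}$ is positive away from $0$, and $|x_+|^2=o(g(x_+))$.

Taking $r^2=g(x_+)$ in \eqref{eq:grad} gives $x_+\cdot\nabla g=(2+o(1))g$. Thus $g(\lambda x_+)/g(x_+)\to\lambda^2$ as $x_+\to0$. It follows that the $k$-dimensional volume $V(\tau)=|\{g\leq\tau\}|$ satisfies
\begin{equation}\label{eq:regvar}
V(\lambda\tau)/V(\tau)\to\lambda^{k/2}\qquad(\tau\to0,\ \lambda>0).
\end{equation}

Taking $r^2=|x_-|^2+|s(x)|$ in \eqref{eq:grad} gives $|\nabla_Ks|\leq C(|x_-|^2+|s|)^{1/2}$. If $s(x)<0$, then $s$ vanishes somewhere on the segment from $x_+$ to $x$. By Gronwall's inequality, $|s|\leq C|x_-|^2$ on the whole segment, and in particular $g(x_+)\leq C|x_-|^2$. Integrating \eqref{eq:grad} along such segments yields
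\[
s_r(x)=s_r(x_+)-\tfrac12x_-\cdot\rho(r^2)x_-+o(1),
\]
uniformly where $x_-$ and $s_r(x_+)$ are bounded.

Let $\tau\to0$ along a sequence with $\rho(\tau)\to\rho$. For $y\in K$ put
\[
\sigma(y)=\tfrac12y\cdot\rho y-1,\qquad a(\sigma)=\sigma_+^{k/2}.
\]
By the above and \eqref{eq:regvar}, the cross-section $\{x_+:s(x_++\sqrt\tau y)\leq-\tau\}$ has measure $V(\tau)(a(\sigma(y))+o(1))$. For fixed $y$ it lies in a ball of radius $o(\sqrt\tau)$. Its measure is always at most $V(C\tau|y|^2)\leq CV(\tau)(1+|y|)^{k+1}$.

\smallskip\noindent\emph{Step 4: the ratio diverges.}
Let $b(\tau)=\tau^{-k/2}V(\tau)$. By \eqref{eq:regvar}, negligible terms are $o(b)$. Write $\langle F\rangle=\int_KF(y)G(-1,y)\,dy$. From \eqref{eq:L} and dominated convergence,
\[
\tau\tr(L'|_K)=b\,\big(\langle\Delta_y(a\circ\sigma)\rangle+o(1)\big),\qquad
\tau\tr L'=b\,\big(\langle\Delta_y(a\circ\sigma)\rangle-\tfrac k2\langle a\rangle+o(1)\big).
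\]
Gaussian integration by parts gives
\[
\langle\Delta_y(a\circ\sigma)\rangle=\langle(\sigma+1)a'\rangle=\tfrac k2\langle a\rangle+\langle a'\rangle .
\]
The chain rule gives $\langle\Delta_y(a\circ\sigma)\rangle=\tr\rho\,\langle a'\rangle+\langle a''|\rho y|^2\rangle$. Hence
\[
\tau(\log\tr L)'=\frac b{\tr L}\big(\langle a'\rangle+o(1)\big),\qquad
\tau(\tr\rho)'=\frac b{\tr L}\big(\langle a''|\rho y|^2\rangle+o(1)\big).
\]
Since $k\geq2$, $a''$ is a nonzero nonnegative measure on $[0,\infty)$. By \eqref{eq:trrho}, $\rho$ has a positive eigenvalue, so $\sigma$ takes every value in $[0,\infty)$, with $\nabla\sigma\neq0$ there. Both averages are therefore positive.

Every sequence $\tau\to0$ has a subsequence to which this applies. Consequently $(\tr\rho)'\geq c(\log\tr L)'$ for a.e.\ small $\tau$, with a fixed $c>0$. As $\tr L(0+)=0$, integration gives $\tr\rho(\tau)\to-\infty$. This contradicts Step 1.
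\end{proof}

\section{Structure and stability of nondegenerate singularities}\label{sec:nondeg}

We first show that nondegeneracy is an open condition which isolates the singular point. We then prove the normal form, and use it to show that the point survives perturbation.

\subsection{Isolation}\label{ss:isolation}

Fix a singular point at the origin, not necessarily nondegenerate. Choose $r_0$ so that $|\{s=-r_j^2\}|=0$ for all $j$; this excludes only countably many values. From now on $\alpha_j=\alpha_j^1$ and $\beta_j=\beta_j^1$. For the derivative $\p_h$ of a solution we use $N=C_0|h|$, where $C_0$ is a common Lipschitz bound.

By Lemmas \ref{lem:flat} and \ref{lem:step}, there are $j_0$ and a neighborhood $\cU$ of $(w,0)$ such that \eqref{eq:step} holds with $\delta=10^{-4}$ at all scales $r_j$, $j\geq j_0$. This applies to the derivatives and differences of solutions in $\cU$, each centered at a singular point. We may increase $j_0$ and shrink $\cU$ at will.

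\begin{lemma}\label{lem:criterion}
Let $j\geq j_0$.
\begin{enumerate}
\item[(i)] Let $z^1,z^2$ be singular points of $w^1,w^2$, with both pairs in $\cU$. Then $f=w^1(z^1+\cdot)-w^2(z^2+\cdot)$ satisfies $\alpha_j(f)\leq\beta_j(f)$.
\item[(ii)] Let $\tilde z$ be singular for $\tilde w$, with $(\tilde w,\tilde z)\in\cU$. Suppose that $\alpha_j\geq\beta_j$ for $\p_e\tilde w(\tilde z+\cdot)$ and all $e\neq0$. Then $\tilde z$ is nondegenerate. Its averaged Hessians $\widetilde M(r_i^2)$, $i\geq j$, are invertible and all have the same signature.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\alpha_j\geq\beta_j$, then Lemma \ref{lem:cone}(a) gives $\alpha_i\geq cr_i^{5/4}$ for $i\geq j$. This proves (i), since $f=O(r^2)$. It also proves the nondegeneracy in (ii).

Let $f=\p_e\tilde w(\tilde z+\cdot)$. Since $f=O(r)$, the same lemma with $\ell=0$ shows that $\alpha_i^0<\beta_i^0/10$. Together with $\beta_i\leq\alpha_i$, this gives $\alpha_i+\beta_i\leq3\|\Pi_1[f]_{r_i}\|$. Up to a negligible multiple of $|e|$, we have $\Pi_1[f]_r=r\,\widetilde M(r^2)e\cdot y$. Hence $\widetilde M(r_i^2)e\neq0$. Projecting \eqref{eq:step} onto $H_1$ gives
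\[
|\widetilde M(r_{i+1}^2)e-\widetilde M(r_i^2)e|\leq\tfrac12|\widetilde M(r_i^2)e| .
\]
So the segment joining two consecutive matrices consists of invertible symmetric matrices.
\end{proof}

\begin{proposition}\label{prop:isolated}
Suppose that the origin is nondegenerate.
\begin{enumerate}
\item[(i)] There is a neighborhood of the origin in which every solution close to $w$ has at most one singular point. Such a point is nondegenerate, and for large $j$ its matrix $\widetilde M(r_j^2)$ has the signature of $M(r_j^2)$.
\item[(ii)] Uniformly in unit vectors $e$, and locally uniformly in $\lambda>0$,
\[
\sup_{Q_r^-}|\p_ew|\leq Cr|M(r^2)e|,\qquad |M(\tau)e|\geq c\tau^{1/8},\qquad M(\lambda\tau)e=M(\tau)e+o(|M(\tau)e|).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
No derivative $\p_hw$ with $h\neq0$ is $O(r^{3/2})$. For spatial $h$ this is the definition, and otherwise it follows from $m>0$. By Lemma \ref{lem:mode}, $\beta_j=o(\alpha_j)$ for each $h$. Cone invariance and compactness of the unit sphere give $j_1\geq j_0$ such that
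\[
\alpha_{j_1}(\p_hw)\geq4\beta_{j_1}(\p_hw)\qquad\text{for all }h\neq0.
\]
As $(\tilde w,z)\to(w,0)$, we have $[\p_h\tilde w(z+\cdot)]_{r_{j_1}}\to[\p_hw]_{r_{j_1}}$ in $H$. Indeed, the functions are bounded and converge off the null set $\{s=-r_{j_1}^2\}$.

Lemma \ref{lem:criterion}(ii) now gives the second sentence of (i). Suppose that $\tilde w$ had two singular points $z^1\neq z^2$ near the origin. Then $\tilde w(z^1+\cdot)-\tilde w(z^2+\cdot)$ is an average of translates of $\p_{z^1-z^2}\tilde w$, so it satisfies $\alpha_{j_1}>\beta_{j_1}$. This contradicts Lemma \ref{lem:criterion}(i).

For (ii), note that the index $j_1$ does not depend on $e$, and that $\p_ew=O(r)$. The proof of Lemma \ref{lem:mode} therefore applies with $\ell=1$, even when $e$ varies with $r$. The limits are nonzero linear functions, and testing against $\nabla G$ identifies them with the normalized limits of $M(\lambda r^2)e\cdot x$. This gives the first and third estimates. The second follows from $\alpha_j\geq cr_j^{5/4}$.
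\end{proof}

\subsection{The normal form}

The obstacle problem has a unique solution $W_A$ of quadratic growth that equals $p$ for $t\leq0$, because the modulus of a difference of solutions is subcaloric. By uniqueness, $W_A$ is homogeneous and independent of $x_-$, and $w_r\to W_A$ on $\R^{1+d}$. Since $m>0$, the strong maximum principle shows that $W_A$ satisfies \eqref{eq:obs}. By Theorem \ref{thm:known}(ii) and homogeneity, its freezing time $S_A$ is continuous and homogeneous of degree two. It is positive where $x_+\neq0$, because $W_A(0,\cdot)$ is.

\begin{lemma}\label{lem:shape}
If $w-p$ is not $O(r^{5/2})$, then
\[
s(x)=S_A(x_+)-\frac{x\cdot L(|x|^2)x}{2m}+o\big(|x_+|^2+\e(|x|^2)|x|^2\big).
\]
\end{lemma}

\begin{proof}
Let $x\to0$ along a sequence, and put $r=|x|$, $y=x/r$ and $\e=\e(r^2)$. We may assume that $y\to\hat y$ and that $\omega_r=(w_r-p)/\e\to q$ as in Lemma \ref{lem:second}. As $m>0$, the matrix $\Lambda$ is nonnegative with range in $K$. Set
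\[
b=-q(0,\hat y_-)=\tfrac12\hat y\cdot\Lambda\hat y\geq0,\qquad t_1=-\e b/m,\qquad\lambda^2=|y_+|^2+\e .
\]
Consider the solutions
\[
\widetilde W(t,x')=\lambda^{-2}w_r(t_1+\lambda^2t,\,y_-+\lambda x')=p(t,x')+\frac\e{\lambda^2}\big(b+\omega_r(t_1+\lambda^2t,\,y_-+\lambda x')\big).
\]
It suffices to show that $\widetilde W\to p$ on $\{t\leq0\}$. Indeed, then $\widetilde W\to W_A$, and Lemma \ref{lem:basic}(i) gives $s_r(y)=t_1+\lambda^2(S_A(y_+/\lambda)+o(1))$, which is the claim. The convergence is clear if $\e/\lambda^2\to0$, since $\omega_r$ is locally bounded on $\{t\leq0\}$. So we may assume that $\lambda\to0$, and must show that $\omega_r\to-b$ at the points in question.

Fix $\kappa>0$. On the cylinder $(-\delta,0]\times B_\varrho(y_-)$ consider the caloric functions
\[
B^\pm(t,x')=-b\pm\kappa\pm\Gamma\big(|x'-y_-|^2+2dt\big).
\]
Choose $\varrho$ so that $|q+b|\leq\kappa/4$ on $[-\varrho,0]\times B_{2\varrho}(\hat y_-)$. Then choose $\Gamma$ with $\Gamma\varrho^2\geq b+\sup|\omega_r|$ on that set, and $\delta\leq\varrho$ with $2d\Gamma\delta\leq\kappa/2$. For small $r$, we have $B^-\leq\omega_r\leq B^+$ on the parabolic boundary of the cylinder.

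Since $\omega_r$ is supercaloric, $\omega_r\geq B^-$ inside. The function $p+\e B^+$ satisfies $(\p_t-\Delta)(p+\e B^+)=-1$. For $t\leq t_1$ and small $\e$ it is at least $-(m-2d\Gamma\e)t-\e(b-\kappa)\geq0$. By comparison, $w_r\leq p+\e B^+$ for $t\leq t_1$. Hence $|\omega_r+b|\leq\kappa+o(1)$ at the points in question, and $\kappa$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Propositions \ref{prop:m} and \ref{prop:isolated} show that $m>0$ and that the point is isolated. After a dilation, it is the only singular point in $Q_2$. If $n=0$, then \eqref{eq:normal} follows from $w_r\to W_A$ and Lemma \ref{lem:basic}(i).

Let $n\geq1$. For a unit vector $e\in K$ we have $|Le|=|Me|\geq c\tau^{1/8}$, so $w-p$ is not $O(r^{5/2})$. By Lemmas \ref{lem:second} and \ref{lem:shape}, it remains to prove that
\begin{equation}\label{eq:goal}
L(\tau)=\frac{m}{2\log\log(1/\tau)}\,\big(P_K+o(1)\big),
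\end{equation}
where $P_K$ is the orthogonal projection onto $K$. Since $\e(\tau)=\tau^{o(1)}$, negligible terms are much smaller than every quantity below, and we omit them.

\smallskip\noindent\emph{Step 1: slow variation.}
By Lemma \ref{lem:second}, $\e(\lambda\tau)\leq C\lambda^{1/2}\e(\tau)$ for $\lambda\geq1$. If $s(x)\leq-\tau$, then Lemma \ref{lem:shape} gives $\tau\leq C\e(|x|^2)|x|^2$, and hence $|x|^2\geq c\tau\e(\tau)^{-2/3}$. By \eqref{eq:L} and the decay of $G$,
\[
\tau|L'(\tau)|+\int\zeta\chi G\,dx\leq\e(\tau)^2
\]
for small $\tau$. Therefore
\begin{equation}\label{eq:slow}
L(\tau')=L(\tau)+o(\e(\tau))\qquad\text{for }\tau/4\leq\tau'\leq\tau\e(\tau)^{-3}.
\end{equation}

Define a measure on $\{s<0\}$ by $d\varpi=\zeta(x)G(s(x),x)\,dx$, and let $\vartheta(\tau)=\varpi(\{s\geq-\tau\})$. The equation $\eta_t-\Delta\eta=-\chi_t$ gives $\vartheta(\tau)=\int\zeta\eta G\,dx-m$. By \eqref{eq:L},
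\begin{equation}\label{eq:theta}
\vartheta=\tr L+o(\e),\qquad (1-o(1))\e\leq\vartheta\leq(n+o(1))\e .
\end{equation}
Using $\nabla\chi=-\chi_t\nabla s$ and the coarea formula, we can also rewrite \eqref{eq:L} as
\begin{equation}\label{eq:Mprime}
M'(\tau)e=\int_{\{s=-\tau\}}\p_es\;\frac{x}{2\tau}\;\frac{\zeta G}{|\nabla s|}\,d\mathcal H^{d-1}.
\end{equation}

\smallskip\noindent\emph{Step 2: concentration of $\varpi$.}
Let $\tau_j=r_j^2$, $\e_j=\e(\tau_j)$, $\vartheta_j=\vartheta(\tau_j)$ and $R_j^2=2m/\e_j$. Put
\[
I_j=\{\tau_{j+1}<-s\leq\tau_j\},\qquad Y(x)=|x|^2/|s(x)| .
\]
For $x\in I_j$ with $Y\leq\e_j^{-2}$, Lemma \ref{lem:shape} and \eqref{eq:slow} give
\begin{equation}\label{eq:onI}
|s(x)|+S_A(x_+)=\frac{x\cdot L(\tau_j)x}{2m}+o(\e_j|x|^2).
\end{equation}
Thus $Y\geq(1-o(1))R_j^2$ on $I_j$. On $I_j$ we also have $G(s(x),x)\leq C\tau_j^{-d/2}e^{-Y/4}$ and $Y\geq|x|^2/\tau_j$, which gives upper bounds for $\varpi$.

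For a lower bound, take a unit vector $e\in K$ with $e\cdot L(\tau_j)e=(1-o(1))\e_j$. On the ball with center $R_j\sqrt{\tau_j/2}\,e$ and radius $\kappa\sqrt{\tau_j}$, Lemma \ref{lem:shape} gives $s=-\tau_j/2+O(\kappa^2\tau_j)$. For small $\kappa$ this ball lies in $I_j$, and $Y\leq(1+C\kappa^2)R_j^2$ on it. Combining the two bounds,
\begin{equation}\label{eq:flux}
\vartheta_j-\vartheta_{j+1}=\varpi(I_j)=e^{-(1+o(1))R_j^2/4},
\end{equation}
and, for each fixed $\kappa>0$,
\begin{equation}\label{eq:tail}
\int_{I_j\cap\{Y>(1+\kappa)R_j^2\}}Y^2\,d\varpi=o(\varpi(I_j)).
\end{equation}

\smallskip\noindent\emph{Step 3: a directional bound for $\nabla s$.}
We claim that, for small $x$ with $s(x)<0$,
\begin{equation}\label{eq:ds}
|\p_es(x)|\leq C|x|\,|M(|x|^2)e| .
\end{equation}
Let $r=|x|$. On $Q_3^-$ we have $|\p_ew_r|\leq C|M(r^2)e|$, by Proposition \ref{prop:isolated}(ii). Since $w_r\to W_A$, we also have $-\p_tw_r\geq c$ on $Q_3^-\cap\{w_r\geq c_d/4\}$. So Lemma \ref{lem:order}(ii) applies at $(s_r(x/r),x/r)$ with $R=1$ and $X=\pm\p_e-\lambda\p_t$, if $\theta$ and then $\lambda$ are suitable multiples of $|M(r^2)e|$. This proves \eqref{eq:ds}.

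By Proposition \ref{prop:isolated}(ii), $|M(\lambda\tau)e|\leq C\lambda^{1/2}|M(\tau)e|$ for $\lambda\geq1$. Hence
\begin{equation}\label{eq:ds1}
|\p_es(x)|\leq CY^{1/2}|x|\,|M(\tau_j)e|\qquad\text{on }I_j .
\end{equation}
By \eqref{eq:Mprime}, \eqref{eq:flux} and \eqref{eq:tail}, the variation of $Me$ over $[\tau_{j+1},\tau_j]$ is at most
\[
C|M(\tau_j)e|\int_{I_j}Y^{3/2}d\varpi\leq\e_j^2\,|M(\tau_j)e| .
\]
Summing this over $O(\log(1/\e_j))$ consecutive intervals improves \eqref{eq:ds1} to
\begin{equation}\label{eq:ds2}
|\p_es(x)|\leq C|x|\,|M(\tau_j)e|\qquad\text{on }I_j\cap\{Y\leq\e_j^{-2}\}.
\end{equation}

\smallskip\noindent\emph{Step 4: the small eigenvalues equalize.}
Let $\lambda_*(\tau)=\min_{|e|=1}|M(\tau)e|>0$. This function is locally Lipschitz. For a.e.\ $\tau$ we have $|\lambda_*'|=|e\cdot M'e|$, for some unit eigenvector $e=e(\tau)$ of $M(\tau)$ with $|Me|=\lambda_*$.

Fix $\kappa>0$, and consider large $j$ for which $\lambda_*(\tau_j)\leq(1-\kappa)\e_j$. Let $\kappa'>0$ be much smaller than $\kappa$. Take $x\in I_j$ with $Y\leq(1+\kappa')R_j^2$, and put $\tau=-s(x)$. By \eqref{eq:onI},
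\[
x\cdot L(\tau)x\geq(1-C\kappa')\e_j|x|^2,\qquad x\cdot Ax\leq CS_A(x_+)\leq C\kappa'\e_j|x|^2 .
\]
So $-x\cdot M(\tau)x\geq(1-C\kappa')\e_j|x|^2$. All eigenvalues of $-M(\tau)$ are at most $(1+o(1))\e_j$, and the one belonging to $e(\tau)$ is at most $(1-\kappa+o(1))\e_j$. It follows that
\[
(x\cdot e(\tau))^2\leq C(\kappa'/\kappa)|x|^2 .
\]
Insert this and \eqref{eq:ds2} into \eqref{eq:Mprime}, and use \eqref{eq:tail} and \eqref{eq:ds1} for the remaining $x$. We obtain
\[
\Big|\log\frac{\lambda_*(\tau_j)}{\lambda_*(\tau_{j+1})}\Big|\leq C\Big(\frac{\kappa'}\kappa\Big)^{1/2}R_j^2\,\varpi(I_j)+o(\varpi(I_j)).
\]
Since $R_j^2\leq C/\vartheta_j$, the right-hand side is at most $\frac12\log(\vartheta_j/\vartheta_{j+1})$ if $\kappa'$ is small and $j$ is large.

Let $b_j=\lambda_*(\tau_j)/\vartheta_j$, so that $b_{j+1}/b_j\to1$. If $b_j\leq(1-2\kappa)/n$ and $j$ is large, then $\lambda_*(\tau_j)\leq(1-\kappa)\e_j$ by \eqref{eq:theta}. In that case we have just shown that
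\[
\log b_{j+1}\geq\log b_j+\tfrac12\log(\vartheta_j/\vartheta_{j+1}).
\]
Since $\vartheta_j\downarrow0$ and $\kappa$ is arbitrary, $\liminf b_j\geq1/n$.

Up to $O(\e^2)$, the $n$ small eigenvalues of $-M$ are those of $L|_K$. By Lemma \ref{lem:second} they are at least $-o(\e)$, and by \eqref{eq:theta} their sum is $\vartheta+o(\e)$. Each has modulus at least $(1-o(1))\vartheta/n$. Hence each equals $(1+o(1))\vartheta/n$, and
\[
L=\frac\vartheta n\,(P_K+o(1)).
\]

\smallskip\noindent\emph{Step 5: the rate.}
With $a=mn/2$, equation \eqref{eq:flux} becomes $\vartheta_j-\vartheta_{j+1}=e^{-(a+o(1))/\vartheta_j}$. The increments of the sequence $e^{a'/\vartheta_j}$ therefore tend to $0$ if $0<a'<a$, and to $\infty$ if $a'>a$. It follows that $\vartheta_j\log j\to a$. Since $\log j\sim\log\log(1/\tau_j)$, this is \eqref{eq:goal}.
\end{proof}

\subsection{Stability}

By \eqref{eq:goal}, the index of a nondegenerate point is the number of negative eigenvalues of $M(\tau)$ for small $\tau$. This is also true, trivially, for index $0$.

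\begin{proof}[Proof of Theorem \ref{thm:stable}]
Uniqueness, nondegeneracy and the value of the index follow from Proposition \ref{prop:isolated}(i) and the preceding remark. It remains to find, for each small $\varrho$ and all large $i$, a critical point of $s^i$ in $\overline{B_\varrho}$. We use a linking argument.

By \eqref{eq:normal}, in $\overline{B_\varrho}\setminus\{0\}$ we have $s>0$ on $K^\perp$, $s<0$ on $K$, and $\nabla s\neq0$. By Lemma \ref{lem:basic}(i), $|\nabla s^i|\geq c>0$ on the annulus $\mathcal A=\{\varrho/2\leq|x|\leq\varrho\}$ for large $i$. Choose $\delta$ with $3\delta<c\varrho/2$ and $s<-3\delta$ on $K\cap\mathcal A$. Take $i$ so large that $|s^i-s|\leq\delta$ in $\overline{B_\varrho}$.

Suppose that $s^i$ has no critical point in $\overline{B_\varrho}$, so that it is smooth there. Move each $x\in K\cap\overline{B_\varrho}$ along the field $-\nabla s^i/|\nabla s^i|^2$ for the time $(s^i(x)+2\delta)_+\leq3\delta$. Points of $\mathcal A$ do not move, and the other points have too little time to cross $\mathcal A$. We obtain a continuous map $\Phi:K\cap\overline{B_\varrho}\to\overline{B_\varrho}$, equal to the identity on $K\cap\p B_\varrho$, with $s^i\circ\Phi\leq-2\delta$. By degree theory, $P_K\Phi$ has a zero. Thus the image of $\Phi$ meets $K^\perp$, where $s^i\geq-\delta$. This is a contradiction.
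\end{proof}

\section{Generic regularity of maximal solutions}\label{sec:generic}

We now return to maximal solutions and prove Theorem \ref{thm:generic}. We first remove degenerate singular points without changing the transition zone, and then remove the singularities of the transition zone itself. For a ball $B$, we write $\lambda B$ for the concentric ball with $\lambda$ times the radius.

\subsection{Perturbations that preserve the transition zone}

Fix $\mu\in\cX$ and a ball $B$ with $3B\subset\Sigma$. We consider $\varphi\in C_c^\infty(B)$ that are small in the $C^3$ norm, which we denote by $|\varphi|$. Then $\mu-\Delta\varphi\in\cX$, and $v+\varphi>0$ in $E$.

The density $\chi_\Sigma$ is admissible for $\mu-\Delta\varphi$, with potential $v+\varphi$. A minimizer $\psi$ of $J_\mu$ is harmonic in $B$, so $J_{\mu-\Delta\varphi}(\psi)=J_\mu(\psi)=-\int_\Sigma u$. By duality, $\chi_\Sigma$ is optimal. The potential $w^\varphi$ of the maximal solution with data $\mu-\Delta\varphi$ therefore solves
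\begin{equation}\label{eq:family}
w^\varphi_t-\Delta w^\varphi=-\chi_\Sigma\chi_{\{w^\varphi>0\}},\qquad w^\varphi(0,\cdot)=v+\varphi .
\end{equation}
In particular, it solves \eqref{eq:obs} over $3B$. The comparison principle holds for \eqref{eq:family}, and $|w^\varphi-w^{\varphi'}|$ is subcaloric in all of $(0,\infty)\times\R^d$.

Let $\Omega=\{w>0\}$, and let $\xi$ be Brownian motion with generator $\Delta$, started at $0$. Define the killed heat flow
\[
P\varphi(t,x)=\mathbb E\big[\varphi(x+\xi_t);\ (t-t',x+\xi_{t'})\in\Omega\text{ for all }t'\in[0,t]\big].
\]
By Proposition \ref{prop:max}(a) and time reversal, $\eta=P\mu$. By optional stopping, a nonnegative caloric function in $\Omega$ with continuous initial values $g$ on $E$ is at least $Pg$.

\begin{lemma}[Linearization]\label{lem:linearize}
Suppose that $\varphi_i,\varphi_i'\to0$ and $(\varphi_i-\varphi_i')/\lambda_i\to\varphi\in C_c^\infty(B)$ in $C^3$, where $\lambda_i\downarrow0$. Then the functions $F_i=(w^{\varphi_i}-w^{\varphi_i'})/\lambda_i$ are uniformly bounded, converge to $P\varphi$ locally uniformly in $\Omega$, and vanish where $t\geq s(x)+o(1)$. In particular, $F_i(t,\cdot)\to P\varphi(t,\cdot)$ in $L^2(\R^d)$ whenever $|\{s=t\}|=0$.
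\end{lemma}

\begin{proof}
For a short time, all the perturbed temperatures are bounded below on $\overline B$ by a fixed positive constant. With $\theta=C\|\varphi'-\varphi''\|_\infty$, it follows that $w^{\varphi'}(\theta,\cdot)\leq w^{\varphi''}(0,\cdot)$ for any small $\varphi',\varphi''$. By comparison,
\[
w^{\varphi'}(t+\theta,\cdot)\leq w^{\varphi''}(t,\cdot)\qquad\text{for all }t\geq0.
\]
Applied to the pairs $(\varphi_i,0)$ and $(\varphi_i',0)$, in both orders, this shows that the freezing times differ from $s$ by $o(1)$, uniformly.

By the maximum principle, the $F_i$ are bounded. They are eventually caloric on each compact subset of $\Omega$. So a subsequence converges locally uniformly in $\Omega$, up to $t=0$, to a caloric function $F$ with initial values $\varphi$. The displayed inequality for the pair $(\varphi_i,\varphi_i')$, in both orders, gives $|F|\leq C\eta$ in the limit. Hence $C\eta\pm F\geq P(C\mu\pm\varphi)=C\eta\pm P\varphi$, and so $F=P\varphi$.
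\end{proof}

\begin{lemma}[Approximate controllability]\label{lem:control}
Let $t_1>0$, and let $E_0$ be the component of $E$ containing $B$. The functions $P\varphi(t_1,\cdot)$, $\varphi\in C_c^\infty(B)$, are dense in $L^2(E_0\cap\{s>t_1\})$.
\end{lemma}

\begin{proof}
Extend $\Omega$ to negative times by $(-\infty,0)\times E$. Let $g$ be orthogonal to all these functions, and for $t<t_1$ define
\[
Z(t,x)=\mathbb E\big[g(x+\xi_{t_1-t});\ (t+t',x+\xi_{t'})\in\Omega\text{ for all }t'\in[0,t_1-t]\big].
\]
Then $\int Z(0,\cdot)\varphi=\int g\,P\varphi(t_1,\cdot)=0$, so $Z(0,\cdot)=0$ in $B$. The function $Z$ solves the backward heat equation in $\Omega\cap\{t<t_1\}$, so $Z(0,\cdot)$ is analytic in $E_0$. It also vanishes outside $E_0$. Therefore $Z(0,\cdot)\equiv0$.

The closed set $\Omega^c$ is invariant under forward time shifts. We can thus choose smooth potentials $V_i\geq0$ with bounded derivatives and $\p_tV_i\geq0$, equal to $i^3$ within distance $1/i$ of $\Omega^c$, and vanishing beyond distance $3/i$. Let $Z_i$ solve
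\[
\p_tZ_i+\Delta Z_i=V_iZ_i,\qquad Z_i(t_1,\cdot)=g.
\]
A Brownian path that meets $\Omega^c$ stays within distance $1/i$ of it for a time much longer than $i^{-3}$. A path that avoids $\Omega^c$ eventually avoids the support of $V_i$. By the Feynman--Kac formula and dominated convergence, $Z_i(t,\cdot)\to Z(t,\cdot)$ in $L^2$ for each $t<t_1$.

Let $h(t)=\int Z_i^2\,dx$. Then
\[
h'=2\int\big(|\nabla Z_i|^2+V_iZ_i^2\big),\qquad h''=4\int(\p_tZ_i)^2+2\int Z_i^2\,\p_tV_i .
\]
Since $\p_tV_i\geq0$, we get $hh''\geq(h')^2$, so $h$ is log-convex. In the limit,
\[
\|Z(t,\cdot)\|_2\leq\|Z(0,\cdot)\|_2^{1-t/t_1}\|g\|_2^{t/t_1}=0\qquad(0<t<t_1).
\]
Finally, $Z(t,\cdot)\to g$ in $L^2_{\rm loc}(\{s>t_1\})$ as $t\uparrow t_1$. Hence $g=0$.
\end{proof}

\subsection{A Sard theorem for singular points}

\begin{proposition}\label{prop:sard}
There is a finite-dimensional space $\mathcal V\subset C_c^\infty(B)$ such that, for almost every small $\varphi\in\mathcal V$, all singular points of $w^\varphi$ over $\overline B$ are nondegenerate.
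\end{proposition}

\begin{proof}
Let $z_0$ be a singular point of $w$ over $\overline B$. Move it to the origin and adopt the setting of Section \ref{ss:isolation}, with $Q_2$ lying over $3B$ and after the initial time. We choose $r_0$ so that the full level sets $\{s=-r_j^2\}\subset\R^d$ are null. Write $r=r_{j_0}$.

\smallskip\noindent\emph{Step 1: prescribing the unstable modes.}
For $b=(b_0,b')\in\R^{1+d}$, let $F_b$ be the killed heat flow started at time $-4r^2$ from
\[
(b_0+b'\cdot x/r)\,\chi_{B_{\Theta r}}.
\]
Then $|F_b|\leq C_\Theta|b|$. Since $m>0$, the distance from $0$ to the ice at time $-r^2$, divided by $r$, tends to infinity as $r\to0$. Choosing first $\Theta$ and then $j_0$ large, we obtain
\[
\|[F_b]_r-(b_0+b'\cdot y)\|\leq|b|/100,\qquad C_\Theta r^4\leq1/100 .
\]
By Lemma \ref{lem:control}, there is a linear map $b\mapsto\varphi_b\in C_c^\infty(B)$ such that $P\varphi_b$ is as close as we wish to $F_b$ in $L^2$ at time $-4r^2$. The two functions are then uniformly close for $t\geq-2r^2$. In particular, the map is injective.

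Lemma \ref{lem:linearize} now provides a closed neighborhood $O$ of the origin and $\epsilon>0$ with the following property. Let $z\in O$, $|\varphi|,|\varphi'|\leq\epsilon$ and $\varphi-\varphi'=\varphi_b\neq0$. Then $g=(w^\varphi-w^{\varphi'})(z+\cdot)$ is bounded by $N=2C_\Theta|b|$ for $t\geq-r^2$, and
\begin{equation}\label{eq:transversal}
\alpha_{j_0}(g)\geq|b|/2,\qquad\beta_{j_0}(g)\leq|b|/8 .
\end{equation}
Indeed, along any sequence with $z\to0$, $\varphi,\varphi'\to0$ and $b/|b|\to\hat b$, the lemma gives $[g]_r/|b|\to[P\varphi_{\hat b}]_r$ in $H$. The sup bound follows from the $L^2$ convergence at time $-4r^2$, because $|g|$ is subcaloric. Shrinking $O$ and $\epsilon$, we may assume that all pairs $(w^\varphi,z)$ lie in $\cU$.

\smallskip\noindent\emph{Step 2: a Lipschitz graph.}
Fix $\varphi_*\in C_c^\infty(B)$, and write $w^b=w^{\varphi_*+\varphi_b}$. Let $\mathcal S$ be the set of $(z,b)$ such that $z\in O$, $|\varphi_*+\varphi_b|\leq\epsilon$, and $z$ is singular for $w^b$. It is compact by Lemma \ref{lem:basic}(i). For $(z,b),(\tilde z,\tilde b)\in\mathcal S$ write
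\begin{equation}\label{eq:split}
f=w^{\tilde b}(\tilde z+\cdot)-w^b(z+\cdot)=\underbrace{(w^{\tilde b}-w^b)(\tilde z+\cdot)}_{g}+\underbrace{w^b(\tilde z+\cdot)-w^b(z+\cdot)}_{g'} .
\end{equation}
We have $|g'|\leq C|\tilde z-z|$, and $\alpha_{j_0}(f)\leq\beta_{j_0}(f)$ by Lemma \ref{lem:criterion}(i). With \eqref{eq:transversal} this gives $|\tilde b-b|\leq C|\tilde z-z|$.

Thus $\mathcal S$ is the graph of a Lipschitz map $\Phi$ over a compact set $\mathcal Z\subset\R^{1+d}$. Extend $\Phi$ to a Lipschitz map of $\R^{1+d}$ into itself. Let $\mathcal Z_0$ be the set of $z\in\mathcal Z$ that are degenerate for $w^{\Phi(z)}$. It is closed by Proposition \ref{prop:isolated}(i).

\smallskip\noindent\emph{Step 3: degenerate points are critical.}
Let $z\in\mathcal Z_0$ be a density point of $\mathcal Z$ at which $\Phi$ is differentiable, and put $b=\Phi(z)$. Take $e\neq0$ with $\p_ew^b(z+\cdot)=O(r^{3/2})$. We claim that $\hat b=D\Phi(z)(0,e)$ vanishes.

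There are $z_i\in\mathcal Z$ and $\lambda_i\downarrow0$ with $z_i=z+\lambda_i(0,e)+o(\lambda_i)$. Then $b_i=\Phi(z_i)=b+\lambda_i\hat b+o(\lambda_i)$. Form $f_i=g_i+g_i'$ as in \eqref{eq:split}, with $(\tilde z,\tilde b)=(z_i,b_i)$, and fix $j>j_0$. Since $g_i'/\lambda_i\to\p_ew^b(z+\cdot)$ uniformly,
\[
\alpha_j(g_i')+\beta_j(g_i')\leq\lambda_i\big(Cr_j^{3/2}+o(1)\big)\qquad(i\to\infty).
\]
Flatness at finitely many scales is an open condition. So, for large $i$, both $w^{b_i}$ and $w^b$ are flat at $z_i$ at the scales $r_{j_0},\dots,r_j$. If $\hat b\neq0$, then \eqref{eq:transversal} and Lemma \ref{lem:cone}(a) give
\[
\alpha_j(g_i)\geq c\lambda_i|\hat b|\,r_j^{5/4},\qquad\beta_j(g_i)\leq\tfrac14\alpha_j(g_i).
\]
Taking first $j$ and then $i$ large, we get $\alpha_j(f_i)>\beta_j(f_i)$. This contradicts Lemma \ref{lem:criterion}(i), and proves the claim.

Hence $\det D\Phi=0$ a.e.\ on $\mathcal Z_0$, and the area formula gives $|\Phi(\mathcal Z_0)|=0$.

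\smallskip\noindent\emph{Step 4: conclusion.}
The singular points of $w$ over $\overline B$ form a compact set. Cover it by the interiors of finitely many neighborhoods $O$ as above. Let $\mathcal V$ be the sum of the corresponding spaces $\{\varphi_b\}$. By Lemma \ref{lem:basic}(i), for small $\varphi$ every singular point of $w^\varphi$ over $\overline B$ lies in one of these neighborhoods.

For each $O$, the small $\varphi\in\mathcal V$ for which $w^\varphi$ has a degenerate point in $O$ form a closed set. By Step 3, it meets every translate of $\{\varphi_b\}$ in a null set. Fubini's theorem completes the proof.
\end{proof}

\subsection{The transition zone}

\begin{lemma}[Uniqueness of the dual minimizer]\label{lem:dualunique}
Let $\mu\in\cX$, and let $O\subset E$ be a ball with $|O\setminus\Sigma|>0$. Then all minimizers of $J_\mu$ coincide in $O$.
\end{lemma}

\begin{proof}
Let $\psi_1,\psi_2$ be minimizers and $f_i=(\psi_i-u)|_E$. By Proposition \ref{prop:max}(b), the open sets $\{f_i<0\}$ agree up to a null set. By the strong maximum principle they are equal; call this set $\Gamma$. It meets $O$.

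The function $h=\psi_1-\psi_2$ is harmonic in $E$ and vanishes on $\p\Gamma\cap E$. Hence $|h|\chi_\Gamma$ is subharmonic and integrable in $E$. Proposition \ref{prop:max}(e), applied to $v$, gives $-\int_\Gamma|h|\mu\geq0$. So $h=0$ in $\Gamma$, and by analyticity in $O$.
\end{proof}

\begin{lemma}\label{lem:zone}
Let $u$ be real analytic, let $\mu\in\cX$, and let $B$ be a ball with $3B\subset E$. There are $\tilde\mu\in\cX$ arbitrarily close to $\mu$, and minimizers $\tilde\psi$ of $J_{\tilde\mu}$, such that $\tilde\psi-u$ and its gradient have no common zero in $\overline B$.
\end{lemma}

\begin{proof}
Let $\psi$ minimize $J_\mu$, and let $f=\psi-u$. Since $\int\mu=|\{f>0\}|$ and $|\{f=0\}|=0$,
\[
J_\mu(\psi+c)-J_\mu(\psi)=\int_0^c|\{-c'<f\leq0\}|\,dc'=o(c)\qquad(c\downarrow0).
\]
Let $\phi$ be a radial mollifier whose support has half the radius of $B$. Minimize
\[
J_\mu(\psi')+\frac1{2c}\int_{2B}|\phi*(\psi'-\psi-c)|^2
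\]
over nonnegative subharmonic $\psi'\in L^1(U)$.

A minimizer $\psi_c$ exists. Indeed, with $\nu_0$ as in Definition \ref{def:X}, Proposition \ref{prop:max}(e) gives $J_\mu(\psi')\geq(1-\sup\nu_0)\int\psi'-\int u$. So minimizing sequences are bounded in $L^1$ and, being subharmonic, precompact in $L^1_{\rm loc}$. Near $\p U$ we have $\mu<1$, so the integrand of $J_\mu$ is at least $-u$ there, and Fatou's lemma applies.

Comparing with $\psi+c$, we find that $\|\phi*(\psi_c-\psi-c)\|_{L^2(2B)}=o(c)$. By convexity, $\psi_c$ minimizes $J_{\mu+g_c}$, where
\[
g_c=-c^{-1}\phi*\big(\chi_{2B}\;\phi*(\psi_c-\psi-c)\big)\to0\qquad\text{in }C^\infty(\overline U).
\]
By Proposition \ref{prop:max}(b) and (d), $\psi_c$ is harmonic near the closure of $\frac52B$ for small $c$. The mean value property then gives $\psi_c=\psi+c+o(c)$ in $C^1(\overline B)$.

If $\psi_c-u$ and its gradient vanished at $x_c\in\overline B$, then $f(x_c)=-c+o(c)$ and $|\nabla f(x_c)|=o(c)$. But $f$ is analytic, so \L ojasiewicz's inequality gives $|\nabla f|\geq c_0|f|^\theta$ near $\{f=0\}\cap\overline B$, with $\theta<1$. This is a contradiction for small $c$.
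\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $B$ range over the balls with rational center and radius such that $3B\subset U$, and let $j$ range over the positive integers.

(i) Let $\mathcal D_{B,j}$ be the set of $\mu\in\cX$ such that $v\geq1/j$ on $3B$, $|3B\setminus\Sigma|=0$, and there is a degenerate singular point over $\overline B$. For such $\mu$ we have $3B\subset\Sigma$, by Proposition \ref{prop:max}(c). The set $\mathcal D_{B,j}$ is closed, by Proposition \ref{prop:max}(d), Lemma \ref{lem:basic}(i) and Proposition \ref{prop:isolated}(i). It has empty interior by Proposition \ref{prop:sard}. Every $\mu$ outside all the sets $\mathcal D_{B,j}$ satisfies (i).

(ii) Let $\mathcal E_{B,j}$ be the set of $\mu\in\cX$ such that $v\geq1/j$ on $3B$, $|3B\setminus\Sigma|\geq1/j$, and $f=|\nabla f|=0$ at some point of $\overline B$, where $f=\psi-u$. By Lemma \ref{lem:dualunique}, the choice of the minimizer $\psi$ does not matter. This set is closed by Proposition \ref{prop:max}(d), and has empty interior by Lemma \ref{lem:zone}.

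Let $\mu$ lie outside all the sets $\mathcal D_{B,j}$ and $\mathcal E_{B,j}$. If $f=|\nabla f|=0$ at $x\in E$, then $x$ has a neighborhood that lies in $\Sigma$ up to a null set. So $x\in\Sigma^\circ$, by Proposition \ref{prop:max}(c). By part (b) of that proposition, $\Sigma$ is open, and near each point of $\p\Sigma\cap E$ it equals $\{f>0\}$, with $\nabla f\neq0$.

Finally, $w>0$ on $[0,\infty)\times(E\setminus\Sigma)$. So a compact subset of $(0,\infty)\times E$ meets the free boundary in a compact set lying over $\Sigma$. By (i), that set contains only finitely many singular points.
\end{proof}

\section{Singularities of every index and subcritical nucleation}\label{sec:examples}

We first construct a model singularity of each index, and then insert it at a small scale into a radial maximal solution.

\begin{lemma}\label{lem:model}
Let $p\in\cP$ have $m>0$, and let $x_1,\dots,x_n$ be coordinates on $\ker A$. There are arbitrarily small $a>0$ for which the solution $W^a$ of the obstacle problem that agrees at $t=-5$ with
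\[
p(t,x)+ae^{-t}\sum_{i=1}^n\cos x_i
\]
satisfies \eqref{eq:obs} and has a nondegenerate singular point of index $n$.
\end{lemma}

\begin{proof}
The displayed function solves $w_t-\Delta w=-1$, and for $-5\leq t<-Ca$ it is positive and strictly decreasing in $t$. So it equals $W^a$ in that range, and $W^a$ satisfies \eqref{eq:obs} by the maximum principle. By comparison, $W^a$ lies between the translates of $W_A$ by $\pm Ca$ in time. Since $W^a$ is even in $x$, it has a singular point $(t_a,0)$, with $t_a=O(a)$.

We apply Lemma \ref{lem:criterion}(ii) with base pair $(W_A,0)$ and $a=r_j^{5/2}$, for large $j$. The explicit formula is valid at time $t_a-r_j^2$, where
\[
\p_eW^a=Ae\cdot x-ae^{-t}\sum_{i=1}^ne_i\sin x_i .
\]
Hence $\alpha_j\geq cr_j^{7/2}|e|$ and $\beta_j\leq Cr_j^4|e|$. The averaged Hessian at this scale is $A-aP_K+o(a)$, which has $n$ negative eigenvalues. So the point is nondegenerate and has index $n$.
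\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
For small $\delta>0$ let $\mu_0=1-\delta$ and $\Sigma=B_1\setminus\overline{B_{\delta^{1/d}}}$. The potential $v=\Delta^{-1}(\chi_\Sigma-\mu_0\chi_U)$ is positive in $U$ and vanishes outside. In $\Sigma$ it equals $\delta V$, where $V$ is the radial solution of $\Delta V=1$ with zero Cauchy data on $\p B_1$. Fix $x_0$ with $|x_0|=1/2$, and let $B_*=B_{1/4}(x_0)$, whose closure lies in $\Sigma$.

Let $q_0=\frac12(x-x_0)\cdot A_0(x-x_0)$, where $A_0\geq0$ is a small matrix of rank $d-n$. Choose a smooth $V_0\geq0$ on $\Sigma$ that equals $V$ outside a compact subset of $B_*$ and equals $q_0$ near $x_0$. It can be chosen independently of $\delta$.

If $d\geq2$ and $n<d$, we can also arrange that $\Delta V_0\geq c>0$. To do so, add to $V$ a small multiple of the fundamental solution with pole $x_0$, cut off inside $B_*$. The result has Laplacian at least $1/2$ away from $x_0$, and tends to $-\infty$ at $x_0$. Let $V_0$ be its regularized maximum with $q_0$ in $B_*$.

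Fix $\delta$ so small that $\delta|\Delta V_0|\leq1/2$. Let $p\in\cP$ have Hessian $A=\delta A_0$, so that $m\geq1/2$, and take a small $a$ from Lemma \ref{lem:model}. Let $\zeta_1\in C_c^\infty(\Sigma)$ be nonnegative and equal to $1$ on $B_*$. For small $\lambda>0$, define $v_\lambda=v$ outside $\Sigma$, and
\[
v_\lambda=\delta V_0+\lambda^2\zeta_1\Big(5m+ae^5\sum_{i=1}^n\cos\frac{(x-x_0)_i}\lambda\Big)\qquad\text{in }\Sigma .
\]
Then $v_\lambda>0$ in $U$, and $v_\lambda-v\in C_c^\infty(\Sigma)$. The density $\mu_\lambda=\chi_\Sigma-\Delta v_\lambda$ is smooth on $\overline U$. In $\Sigma$ it equals $1-\delta\Delta V_0+O(a)+O(\lambda)$. It is therefore positive, and it is less than $1$ when $d\geq2$ and $n<d$.

For small $\theta>0$ we have $v_\lambda-\theta v\geq0$, which means that $\mu_\lambda\preceq(1-\theta)\chi_\Sigma+\theta\mu_0$. So the slack condition holds. If necessary, add to $v_\lambda$ an arbitrarily small multiple of a function in $C_c^\infty(\Sigma)$ whose Laplacian is $1$ on the support of $v_\lambda-v$. By Sard's theorem we may then assume that $\mu_\lambda\in\cX$.

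Let $\psi$ be the constant value of $u$ on $\p B_{\delta^{1/d}}$. Then $\{\psi>u\}=\Sigma$, and $J_{\mu_\lambda}(\psi)=-\int_\Sigma u$. By duality, $\chi_\Sigma$ is optimal for $\mu_\lambda$. Let $w^\lambda$ be the potential of the maximal solution. The rescaling $\lambda^{-2}w^\lambda(\lambda^2(t+5),x_0+\lambda x)$ solves the obstacle problem in $B_{c/\lambda}$ and is bounded by $C\lambda^{-2}$. Up to the arbitrarily small correction, it agrees with $W^a$ in that ball at $t=-5$. By the maximum principle, it converges to $W^a$ locally uniformly as $\lambda\to0$. By Theorem \ref{thm:stable}, for small $\lambda$ the potential $w^\lambda$ has a nondegenerate singular point of index $n$ over $B_*$.

Fix such a $\lambda$. By Lemma \ref{lem:dualunique}, $\psi$ is the only minimizer of $J_{\mu_\lambda}$. By Proposition \ref{prop:max}(b) and (d), for all data close to $\mu_\lambda$ the transition zone contains $B_*$, and the potential is close to $w^\lambda$. A second application of Theorem \ref{thm:stable} shows that the singular point persists, with the same index, on a neighborhood of $\mu_\lambda$ in $\cX$.
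\end{proof}

The restriction $n\leq d-1$ in the subcritical statement is necessary. A point of index $d$ has $m=1$, whereas $m\leq\sup\eta\leq\sup\mu$.

\end{document}
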